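\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{The sharp exponent in Dixon's problem without CFSG}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two random elements of $S_n$ lie in a common primitive group other than $A_n$ or $S_n$ with probability at most $n!^{-1+o(1)}$, making no use of the classification of finite simple groups. The exponent $-1$ is optimal. The previous classification-free bound was $\exp(-c(n\log n)^{1/2})$. With the odd order theorem our bound becomes $\exp(n^{1-c})/n!$. On the way we give a classification-free proof of Cameron's description of the primitive groups of order greater than $\exp(C\log^3 n)$.
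\end{abstract}
\maketitle

\section{Introduction}

Our aim is to prove the following estimate without the classification of finite simple groups (CFSG).

\begin{theorem}\label{thm:main}
Let $p_n$ be the probability that two random elements of $S_n$ lie in a common primitive subgroup not containing $A_n$.
\begin{enumerate}[(1)]
\item We have $p_n\le n!^{-1+o(1)}$.
\item More precisely, $p_n\le \exp(n^{1-c})/n!$ for some $c>0$ and all large $n$.
\end{enumerate}
\end{theorem}

The proof of (1) is elementary. The proof of (2) also uses the Feit--Thompson odd order theorem.

The best earlier CFSG-free bound that we know of is $\exp(-c(n\log n)^{1/2})$, due to Eberhard \cite{E}, following Eberhard and Virchow \cite{EV}. Using CFSG, Babai \cite{B89} obtained $O(n^{\sqrt n}/n!)$. We recover the main term $1/n!$ of his bound, but not the factor $n^{\sqrt n}$. The main term cannot be improved. Indeed, with probability $1/n!$ the first element is an $n$-cycle and the second is a power of it, so $p_n\ge 1/n!$ for prime $n\ge5$.

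Now let $n$ be composite, with least prime factor $p\le\sqrt n$. With probability at least $n^{-1}p^{-n}$ the first element $x$ is an $n$-cycle and the second permutes the orbits of $x^p$. Thus Theorem~\ref{thm:main} is strong enough to compare the two kinds of transitive obstruction to generation.

\begin{corollary}
Let $n$ be composite. Given that two random elements of $S_n$ generate a transitive group not containing $A_n$, this group is primitive with probability at most $n^{-n/2+o(n)}$.
\end{corollary}

We prove Theorem~\ref{thm:main} by bounding first the order and then the number of primitive groups. Both bounds rest on the entropy inequality of Section~\ref{sec:entropy}. The first bound is as follows.

\begin{theorem}\label{thm:order}
There is a constant $C$ such that, if $G\le S_n$ is primitive and $\log|G|>C\log^3n$, then $n=\binom ml^k$ with $1\le l<m/2$ and
\[
A_m^k\le G\le S_m\wr S_k,
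\]
acting on $k$-tuples of $l$-subsets of $\{1,\dots,m\}$.
\end{theorem}

With CFSG this is a theorem of Cameron \cite{C}, valid with a smaller threshold. Without CFSG it was known for $\log|G|>Cn^{1/2}\log^2n$ by work of Babai \cite{B81,B82}, and for $\log|G|>Cn^{1/3}\log^{7/3}n$ by work of Sun and Wilmes \cite{SW}. Our proof uses neither CFSG nor the odd order theorem.

\section{An entropy inequality}\label{sec:entropy}

All groups are finite and act on the right. Logarithms are to base $2$, and $\Ent$ denotes Shannon entropy. For a transitive group $G$ of degree $n\ge2$ put
\[
b(G)=\log|G|/\log n.
\]
Recall that $G$ is \emph{quasiprimitive} if all its nontrivial normal subgroups are transitive. Primitive groups and transitive simple groups are quasiprimitive.

\begin{proposition}\label{prop:entropy}
Let $G\le\Sym(\Omega)$ be quasiprimitive of degree $n$. Every $G$-valued random variable $X$ satisfies
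\begin{equation}\label{eq:entropy}
\frac1n\sum_{\omega\in\Omega}\Ent(\omega^X)\ge\frac{\Ent(X)}{b(G)}.
\end{equation}
In particular, every subgroup $U\le G$ satisfies
\begin{equation}\label{eq:orbits}
\frac1n\sum_{\omega\in\Omega}\log\frac n{|\omega^U|}\le\frac{\log[G:U]}{b(G)}.
\end{equation}
\end{proposition}

\begin{proof}
Write $h(X)$ for the left side of \eqref{eq:entropy}, and let $F(X)=\Ent(X)-b(G)h(X)$. This is a continuous function of the law of $X$, so it attains a maximum $F_0$. We must show that $F_0\le0$.

Let $X,Y$ be independent and let $Z=XY$. Then
\[
\Ent(Z)+\Ent(X\mid Z)=\Ent(X)+\Ent(Y).
\]
For each $\omega\in\Omega$,
\begin{align*}
\Ent(\omega^Z)+\Ent(\omega^X\mid Z)&\le\Ent(\omega^X,\omega^Z)\\
&=\Ent(\omega^X)+\sum_{\beta\in\Omega}\Prob(\omega^X=\beta)\,\Ent(\beta^Y).
\end{align*}
Average over $\omega$, noting that $\sum_\omega\Prob(\omega^X=\beta)=1$. Combining the result with the previous identity gives
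\[
F(Z)+\sum_z\Prob(Z=z)\,F(X\mid Z=z)\ge F(X)+F(Y).
\]
If $F(X)=F(Y)=F_0$, this forces $F(Z)=F_0$. Thus the set of maximizing laws is closed under convolution. It is also closed under limits and under left and right translation.

Take a maximizing law whose support contains $1$, and convolve all its conjugates together. The support of the result contains $1$ and generates a normal subgroup $N$. Its convolution powers therefore tend to the uniform law on $N$, which must be maximizing. If $N=1$ then $F_0=0$. Otherwise $N$ is transitive and $F_0=\log|N|-\log|G|\le0$.

For \eqref{eq:orbits}, take $X$ uniform on $U$.
\end{proof}

\begin{remark}
For $G=S_n$, inequality \eqref{eq:entropy} is equivalent to the sharp subadditivity estimate of Bristiel and Caputo \cite{BC}, which was proved by a different method. The idea that extremizers are closed under convolution comes from the theory of Brascamp--Lieb inequalities, where it is due to Ball (see \cite{BCCT}). Compare also the use of sums and fibres in \cite{GGMT}.
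\end{remark}

\section{The order of a primitive group}

We need the following known results, all of which have elementary proofs.

\begin{enumerate}[(F1)]
\item A $2$-transitive group of degree $n$ not containing $A_n$ has order $\exp(O(\log^3n))$ (Pyber \cite{P}).
\item A primitive group of degree $d$ not containing $A_d$ has order at most $d^{d/2}$ (Bochert; see \cite[Theorem~3.3B]{DM}).
\item If $m$ is large, $U\le S_m$, and $[A_m:U\cap A_m]\le2^{m/100}$, then $U$ has an orbit $D$ with $|D|>0.99m$ and $\Alt(D)\le U$ (see \cite[Theorem~5.2A]{DM}, with $r=\lceil m/100\rceil$).
\item A subdirect product of nonabelian simple groups is a direct product of full diagonal subgroups, one for each part of some partition of the factors (Scott \cite{S}).
\end{enumerate}

We often use that a group of order $N$ has a generating set of size at most $\log N$, and hence has at most $2^{\log^2N}$ subgroups and at most $2^{\log^2 N}$ automorphisms. We also use that the centralizer of a transitive group of degree $d$ has order at most $d$.

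The next two lemmas are not new. The first is a case of a theorem of Kov\'acs and Praeger \cite{KP}, and the second is a CFSG-free fragment of the O'Nan--Scott theorem.

\begin{lemma}\label{lem:section}
An almost simple section $A$ of $S_d$ embeds in $S_d$.
\end{lemma}

\begin{proof}
Write $A=U/K$ with $U\le S_d$, where first $d$ and then $|U|$ is minimal. Then $K$ lies in the Frattini subgroup of $U$, so it is nilpotent. Suppose $K\ne1$ and let $B=Z(K)$. Consider the set consisting of the fixed points of $B$ and the pairs $(\Delta,\beta)$, where $\Delta$ is a $B$-orbit and $1\ne\beta\in B^\Delta$. The group $U$ acts on this set. Each $B^\Delta$ is regular and self-centralizing, so the set has fewer than $d$ elements and the kernel of the action is abelian. The kernel therefore lies in $K$, contrary to the minimality of $d$.
\end{proof}

\begin{lemma}\label{lem:socle}
Let $Q$ be primitive of degree $d\ge2$, and let $M=L_1\times\dots\times L_k$ be a minimal normal subgroup, with each $L_i$ simple. One of the following holds.
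\begin{enumerate}[(a)]
\item $|M|\le d^2$ and $b(Q)\le5\log d$.
\item $M$ is nonabelian, $M_\omega=\prod_i(L_i)_\omega$, and $d=e^k$, where $e=[L_1:(L_1)_\omega]$. The almost simple group $A=N_Q(L_1)/C_Q(L_1)$ embeds in $S_e$, and
\[
b(Q)\le\log|A|/\log e+2\log d.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|Q|\le d\,|\Aut M|$, the first assertion of (a) implies the second. If $M$ is abelian then $|M|=d$, so assume it is not. By primitivity, no $Q_\omega$-invariant subgroup lies strictly between $M_\omega$ and $M$. Hence the product of the projections of $M_\omega$ to the $L_i$ is either $M$ or $M_\omega$.

In the first case (F4) gives $|M_\omega|\le|M|^{1/2}$, because $M_\omega$ contains no $L_i$. Thus (a) holds.

In the second case $M_\omega=\prod_i(L_i)_\omega$, and $d=e^k$ because $Q_\omega$ permutes the $L_i$ transitively. The group $N_Q(L_1)$ acts on the $e$ orbits of $L_2\cdots L_k$. The kernel meets $L_1$ trivially, so centralizes it. Hence $A$ embeds in $S_e$ by Lemma~\ref{lem:section}. Finally, $|Q|\le d\,|A|^kk!$, which gives the bound on $b(Q)$.
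\end{proof}

We recognize alternating groups by the following criterion.

\begin{lemma}\label{lem:glue}
There is a constant $C_0$ with the following property. Let $n\ge2$ and $m\ge C_0\log^2n$, and let $T$ be a simple group of order at most $n^{2m}$. Suppose some $K\le T$ of index at most $n^2$ acts on $m$ points as $A_m$ or $S_m$. Then $T$ is an alternating group.
\end{lemma}

\begin{proof}
Let $X$ be the coset space of $K$ in $T$, and let $\Sigma$ be the coset space of the stabilizer in $K$ of one of the $m$ points. The natural map $\Sigma\to X$ has fibres $D_x$ of size $m$, and $T_x$ induces at least $\Alt(D_x)$ on $D_x$. We will identify these fibres with one another.

Let $J=\lceil\log n\rceil+2$. If $Y\subset X$ and $|Y|\le J$, the pointwise stabilizer $T_Y$ has index at most $n^{2J}\le2^{m/100}$. By (F3), for each $x\in Y$ it has an orbit $D_x(Y)\subset D_x$ of size greater than $0.99m$, on which it induces at least the alternating group. As $m$ is large, $|\Alt(D_x(Y))|\ge2^{3m}$.

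Call $x,y\in Y$ \emph{linked over $Y$} if there is a $T_Y$-equivariant bijection $D_x(Y)\to D_y(Y)$. Such a bijection is unique. If $x,y$ are not linked over $Y$, then the derived group $T_Y'$ induces all of $\Alt(D_x(Y))\times\Alt(D_y(Y))$. Indeed, otherwise it induces a diagonal subgroup by (F4). There is then a unique $T_Y'$-equivariant bijection, and by uniqueness it is $T_Y$-equivariant.

Linkage does not depend on $Y$. If $x,y$ are linked over $\{x,y\}$, by $\phi_{xy}$ say, then $\phi_{xy}$ maps $D_x(Y)$ to a $T_Y$-orbit of the same size, which must be $D_y(Y)$. If they are not, then every bijection $D_x(Y)\to D_y(Y)$ has at least $2^{3m}>[T:T_Y]$ images under $T_{\{x,y\}}$, so it is not fixed by $T_Y$. It follows that linkage is a $T$-invariant equivalence relation on $X$, and that for linked $x,y,z$ we have
\begin{equation}\label{eq:cocycle}
\phi_{yz}(\phi_{xy}(u))=\phi_{xz}(u)\qquad(u\in D_x(\{x,y,z\})).
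\end{equation}

If $Y$ consisted of $J$ pairwise unlinked points, then $T_Y'$ would induce $\prod_{x\in Y}\Alt(D_x(Y))$ by (F4), giving $|T|\ge2^{3mJ}>n^{2m}$. So there are fewer than $J$ classes. Since $T$ is simple and $|T|\ge m!/2>J!$, there is only one.

Define a $T$-invariant graph on $\Sigma$, with loops, by joining $u$ to $\phi_{xy}(u)$ whenever the latter is defined. All the neighbourhoods $N(u)$ have the same size $\nu$, and averaging over a fibre shows that $0.99|X|\le\nu\le|X|$. Averaging \eqref{eq:cocycle} in the same way shows that at least $0.99|X|^2\ge0.99\nu^2$ ordered pairs in $N(u)$ are adjacent. Thus at most $0.01\nu^2$ ordered pairs in $N(u)$ are nonadjacent, and at most $0.01\nu^2$ edges leave $N(u)$.

Let $\lambda=\lambda(u,u')=|N(u)\cap N(u')|/\nu$. A pair $(v,w)$ with $v\in N(u)\cap N(u')$ and $w\in N(u)\setminus N(u')$ is either a nonadjacent pair in $N(u)$ or an edge leaving $N(u')$. Hence $\lambda(1-\lambda)\le0.02$, so $\lambda<0.03$ or $\lambda>0.97$. Consequently $\lambda>1/2$ defines a $T$-invariant equivalence relation on $\Sigma$. Since
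\[
\sum_{u'\in\Sigma}\lambda(u,u')=\nu,\qquad\sum_{u'\in N(u)}\lambda(u,u')\ge0.99\nu,
\]
its classes have size between $0.98\nu$ and $2\nu$. Their number is therefore between $m/2$ and $1.1m$.

So $T$ has a faithful primitive action of some degree $d\le1.1m$. As $|T|\ge m!/2>d^{d/2}$, (F2) shows that $T\cong A_d$.
\end{proof}

\begin{proposition}\label{prop:almostsimple}
There is a constant $C_1$ such that $\log|G|\le C_1\log^3n$ whenever $G\le S_n$ is almost simple and its socle $T$ is not alternating.
\end{proposition}

\begin{proof}
Let $C_1$ be large and take a counterexample with $n$ minimal. Every action of $G$ in which $T$ acts nontrivially is faithful, so $G$ is transitive. If $T$ had $l\ge2$ orbits, the stabilizer of one would act faithfully on it, giving
\[
\log|G|\le\log l+C_1\log^3(n/l)\le C_1\log^3n.
\]
So $T$ is transitive, and then $G$ is primitive by minimality. By (F1) it is not $2$-transitive. Write $b=b(G)>C_1\log^2n$ and $H=G_\alpha$.

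By \eqref{eq:orbits}, the proportion $\eta$ of points lying in $H$-orbits of size at most $n/2$ satisfies $\eta\le(\log n)/b<1$. The remaining points form a single orbit $\Delta$ of size $(1-\eta)n>n/2$. Join two distinct points if they form a pair outside the orbital corresponding to $\Delta$. This gives an undirected graph of valency less than $n/2$. It has an edge because $G$ is not $2$-transitive, so it is connected.

Let $\Gamma$ be the neighbourhood of $\alpha$, and let $N$ be the kernel of $H$ on $\Gamma$. Some $\beta\in\Gamma$ has a neighbour in $\Delta$. The neighbours of $\beta$ in $\Delta$ form a proper $N$-invariant subset, so $N$ is intransitive on $\Delta$. Coarsen the partition of $\Delta$ into $N$-orbits to a system of $d\ge2$ blocks on which $H$ induces a primitive group $Q$. Note that $Q$ is a section of $\Sym(\Gamma)$. Applying \eqref{eq:orbits} to the kernel of $H\to Q$ gives $(1-\eta)\log d\le(\log n+\log|Q|)/b$, whence
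\begin{equation}\label{eq:bQ}
b(Q)\ge b-2\log n.
\end{equation}

We claim that $T_\alpha$ has nontrivial image in $Q$. If not, all its orbits have size at most $n/2$, and \eqref{eq:orbits} applied in $T$ gives $\log|T|\le\log^2n$. Now $T$ has a transitive subgroup with $O(\log n)$ generators. Indeed, if a subgroup has $r\ge2$ orbits, then at least $r-1$ of them have size at most $n/2$. A random element of $T$ preserves each of these with probability at most $1/2$, so adjoining a suitable element reduces the number of orbits by at least $(r-1)/4$. An element of $G$ is determined by its conjugation action on these generators together with the image of $\alpha$. Hence $|G|\le n|T|^{O(\log n)}=\exp(O(\log^3n))$, a contradiction for large $C_1$.

Choose a minimal normal subgroup $M=L_1\times\dots\times L_k$ of $Q$ inside the image of $T_\alpha$. By \eqref{eq:bQ}, case (b) of Lemma~\ref{lem:socle} holds. By Lemma~\ref{lem:section}, the group $A$ embeds in $S_f$, where $f=\min(e,\lfloor n/2\rfloor)$. Moreover,
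\[
\frac{\log|A|}{\log f}\ge b-4\log n>C_1\log^2(n/2)\ge C_1\log^2f.
\]
By the minimality of $n$, we have $L_1\cong A_m$ for some $m\le f$. Since $|A|>2^{C_1}$, we have $m>6$ and so $A\le S_m$. Thus $m\ge\log|A|/\log f\ge b/2$.

The preimage of $N_Q(L_1)$ in $T_\alpha$ has index at most $nk\le n^2$ in $T$, and its image in $A$ contains $A_m$. Also $|T|\le n^b\le n^{2m}$. By Lemma~\ref{lem:glue}, $T$ is alternating, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Apply Lemma~\ref{lem:socle} to $G$. For large $C$ we are in case (b), with $\log|A|/\log e>(C-2)\log^2n$. By Proposition~\ref{prop:almostsimple}, $L_i\cong A_m$, and as above $m\ge(C-2)\log^2n$. Thus $1<e\le2^{m/100}$. By (F3), in the natural action of $L_i$ the subgroup $(L_i)_\omega$ has an orbit $D_i$ of size $m-l$, where $1\le l<m/100$.

The product of the setwise stabilizers of the $D_i$ is a proper $G_\omega$-invariant subgroup of $M$ containing $M_\omega$, so it equals $M_\omega$. Since $M$ is not regular, $C_G(M)=1$. Hence $G\le\Aut M=S_m\wr S_k$, and $G_\omega$ is the stabilizer in $G$ of $(D_1,\dots,D_k)$.
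\end{proof}

\begin{remark}
The complement of the dominant orbital is also the central object in \cite{SW}, and the passage from $\Delta$ to $\Gamma$ resembles a step of Babai's split-or-Johnson procedure \cite{B16}. Lemma~\ref{lem:glue} was suggested by the treatment of nonorthogonal strictly minimal sets in \cite{CHL}.
\end{remark}

\section{Recovering a simple group from a large subgroup}

Without CFSG we have no list of simple groups, so we count them by giving each a short description. Abstract groups are counted up to isomorphism.

\begin{proposition}\label{prop:recover}
For each $\eps\in(0,1)$ there is $\kappa\in(0,1)$ with the following property. Let $H$ be a group, let $n\ge2$ and $N=n|H|$, and suppose $|H|\ge N^\eps$. Then at most $\exp(O_\eps(n^{1-\kappa}\log^5N))$ simple groups contain a copy of $H$ with index $n$.
\end{proposition}

\begin{proof}
Implied constants may depend on $\eps$, and we may assume $n$ is large. Let $T$ be such a group, acting transitively on $\Omega=\{1,\dots,n\}$ with $T_\alpha=H$. Put $\theta=1/b(T)\le1-\eps$ and $\gamma=\eps^2/6$. Choose an integer $k\ge1/\eps$ so large that, with $\kappa=\gamma/(8k+2)$,
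\[
2\rho:=(1-\eps/2)^{k-1}-(1-\eps)^{k-1}/\kappa>0.
\]
Put $K=n^\kappa$.

\emph{Step 1: most orbits of $H$ are large.}
Let $\Delta$ be the union of the $H$-orbits of size at least $n^\gamma$. We claim that $|\Delta|\ge(1-\eps/2)n$.

Join $\beta,\beta'\in\Omega$ if $[T_\beta:T_\beta\cap T_{\beta'}]<n^\gamma$. If the claim fails, the closed neighbourhoods in this undirected graph have size greater than $\eps n/2$. There are then boundedly many components, and hence only one, since $T$ is large and simple. Taking every third vertex of a geodesic shows that the diameter is less than $6/\eps$. The index above is submultiplicative along paths, so every $H$-orbit has size less than $n^{6\gamma/\eps}=n^\eps$. But by \eqref{eq:orbits} some $H$-orbit has size at least $n^{1-\theta}\ge n^\eps$. This proves the claim.

The $H$-set $\Delta$ is determined by a list of at most $n^{1-\gamma}$ subgroups of $H$. After relabelling $\Omega$, we can therefore specify $\Delta$ and the action of $H$ on it with $O(n^{1-\gamma}\log^2N)$ bits.

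\emph{Step 2: words of bounded length are well spread.}
For $s\in T^k$ and $u\in H^k$ let
\[
W_s(u)=u_1s_1u_2s_2\cdots u_ks_k,
\]
and let $\mu_s$ be the law of $W_s(u)$ for uniform $u$. If $X$ is $T$-valued and $u_1\in H$ is uniform and independent of $X$, then $\Ent(u_1s_1X)=\log|H|+\Ent(\alpha^{s_1X})$ for each fixed $s_1$. Averaging over $s_1$ and using \eqref{eq:entropy}, we get
\[
\log N-\E_{s_1}\Ent(u_1s_1X)\le\theta(\log N-\Ent(X)).
\]
Iterating, for uniform $(s,u)$ we have
\[
\E\log\bigl(N\mu_s(W_s(u))\bigr)=\log N-\E_s\Ent(\mu_s)\le\theta^{k-1}\log n.
\]
The negative part of the logarithm on the left has expectation at most $\max_{0<x\le1}x\log(1/x)<1$. So Markov's inequality gives
\[
\Prob\bigl(\mu_s(W_s(u))>K/N\bigr)\le\frac{\theta^{k-1}\log n+1}{\kappa\log n}.
\]

For $\omega\in\Delta$ write $\omega_i=\omega^{u_1s_1\cdots u_is_i}$, with $\omega_0=\omega$. Call $(s,u)$ \emph{good for $\omega$} if $\mu_s(W_s(u))\le K/N$ and $\omega_1,\dots,\omega_{k-1}\in\Delta$. These $k-1$ points are independent and uniform in $\Omega$, so $(s,u)$ is good for $\omega$ with probability at least $\rho$. Goodness does not depend on $s_k$.

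When $(s,u)$ is good for $\omega$, we can evaluate $\omega^{W_s(u)}$ from the action of $H$ on $\Delta$ and the value of each $s_i$ at the single point $\omega_{i-1}^{u_i}$. We call this point the $i$th \emph{query}.

\emph{Step 3: describing one element on $\Delta$.}
Fix $g\in T$. We show that the set
\[
R_g=\{(\omega,\omega')\in\Delta^2:\omega^g=\omega'\}
\]
can be specified with $O(n^{1-\kappa}\log^2N)$ further bits.

Put $\Lambda=|H|^{2k}/N\ge N$ and $\pi=K^{4k}/\Lambda\le1$. Choose $s,t\in T^k$ uniformly, and form a random \emph{sketch} as follows, making all choices independently.
\begin{itemize}
\item For each $i$ and each $\beta\in\Omega$, record the value of $s_i$ at $\beta$ with probability $K^{-2}$. Do the same for $t_i$.
\item Record each solution $(u,v)\in H^k\times H^k$ of $W_s(u)=gW_t(v)$ with probability $\pi$.
\end{itemize}
A given $(u,v)$ is a solution with probability $1/N$ over the choice of $s_k$. So the expected number of records is $2knK^{-2}+K^{4k}=O(nK^{-2})$. Each record takes $O(\log N)$ bits.

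Say that the sketch \emph{certifies} $(\omega,\omega')\in\Delta^2$ if, for some recorded $(u,v)$, the points $\omega^{W_s(u)}$ and $(\omega')^{W_t(v)}$ can be evaluated letter by letter from the records and the action of $H$ on $\Delta$, and are equal. Every certified pair lies in $R_g$. We claim that each $(\omega,\omega')\in R_g$ is certified with probability $\gg1/K$.

Let $\cA$ be the set of solutions $(u,v)$ such that $(s,u)$ is good for $\omega$ and $(t,v)$ is good for $\omega'$. Let $a=|\cA|/\Lambda$. Averaging over $s_k$ first shows that $\E a\ge\rho^2$.

Now fix $s,t$. By goodness, each $u$ and each $v$ occurs in at most $K|H|^k/N$ members of $\cA$. In particular $a\le K$. Given $u_1,\dots,u_{i-1}$ with $\omega_{i-1}\in\Delta$, the $i$th query is uniform on an orbit of size at least $n^\gamma$ as $u_i$ varies. Hence at most $n^{-\gamma}|H|^k$ good $u$ have a prescribed $i$th query, and similarly for $v$. It follows that each member of $\cA$ shares a query, in the same one of the $2k$ positions, with at most $2kKn^{-\gamma}\Lambda$ others.

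Let $Z$ count the members of $\cA$ that are recorded along with the values at all $2k$ of their queries. Each member is counted with probability $\pi K^{-4k}=1/\Lambda$. Two distinct members are both counted with probability at most $\pi^2$, and they are counted independently if they share no query. Therefore $\E(Z\mid s,t)=a$ and
\[
\E(Z^2\mid s,t)\le a+a^2+2kK^2n^{-\gamma}\Lambda^2\pi^2\le(K+1)a+2k,
\]
where we used $K^{8k+2}=n^\gamma$. By Cauchy--Schwarz,
\[
\Prob(Z>0)\ge\frac{(\E a)^2}{(K+1)\E a+2k}\gg\frac1K,
\]
as claimed.

Consequently $O(K\log n)$ independent sketches certify all of $R_g$ with probability at least $3/4$. With probability at least $1/2$ they contain $O(nK^{-1}\log n)$ records in total. Any outcome with both properties is the required description.

\emph{Step 4: describing $T$.}
Since $|\Delta|\ge n/2$, a random choice gives $a_1,\dots,a_l\in T$ with $l=O(\log n)$ and $\Omega=\bigcup_i\Delta^{a_i}$. Let $g_1,\dots,g_r$ generate $T$, where $r\le\log N$, and let $g_0=1$. Specify $R_g$ for each of the $O(\log^3N)$ elements $g=a_ig_ja_{i'}^{-1}$.

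These sets tell us, for all $\omega,\omega'\in\Delta$, whether $\omega^{a_ig_j}=(\omega')^{a_{i'}}$. The case $j=0$ presents $\Omega$ as a quotient of $\Delta\times\{1,\dots,l\}$, and the other cases give the action of the generators on this quotient. Thus $O(n^{1-\kappa}\log^5N)$ bits determine $T$.
\end{proof}

\section{The number of primitive groups}

Fix $0<\eps\le1/10$. For a nonabelian simple group $T$, let $\deg T$ be the least index of a proper subgroup. Call $T$ \emph{thin} if every proper subgroup has order less than $|T|^{2\eps}$.

In fact there are no thin groups. A nonabelian simple group $T$ has even order by Feit and Thompson \cite{FT}, and hence has a proper subgroup of order greater than $|T|^{1/3}$ by Brauer and Fowler \cite{BF}. To keep Theorem~\ref{thm:main}(1) elementary, we use the following substitute for this fact.

\begin{lemma}\label{lem:thin}
Let $B\ge2$ be an integer. If $\eps$ is small enough in terms of $B$, then for large $d$ there are at most $d^{2d/B}$ thin groups of degree $d$.
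\end{lemma}

\begin{proof}
Let $T$ be thin of degree $d$, and let $h=|T|/d$ be the largest order of a proper subgroup. Note that $h\le d^{1/4}$. We first show that $T$ has distinct maximal subgroups $U,V$ with $|U\cap V|>B$.

Suppose not, so that each proper subgroup of order greater than $B$ lies in a unique maximal subgroup. If a Sylow $p$-subgroup of a maximal subgroup has order greater than $B$, it is then a Sylow subgroup of $T$. So for each prime $p$, at most one conjugacy class of maximal subgroups has order with $p$-part greater than $B$. Let $M_1,\dots,M_r$ represent the classes arising in this way for some $p$. Then $|T|\le B!\,h^r$.

For all but at most $B$ values of $i$ we have $|M_i|=mw$, where $w\le B!$ and $m>1$ has no prime factor up to $B$. By Frobenius's theorem on the number of solutions of $x^m=1$, such an $M_i$ has at least $m-1$ elements of order greater than $B$. None of these lies in another maximal subgroup. So the conjugates of $M_i$ account for at least $|T|/(2\cdot B!)$ elements, and these sets are disjoint for different $i$. Hence $r\le B+2\cdot B!$ and $|T|\le h^{B+3\cdot B!}$, which is false for small $\eps$.

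Thus $T=\langle U,V\rangle$, where $K=U\cap V$ has order greater than $B$. Let $T$ act on the $d$ cosets of a subgroup $H$ of order $h$. An element $x\ne1$ has $|C_T(x)|\,|x^T\cap H|/|H|\le h$ fixed points. So each of $U,V,K$ acts semiregularly outside a set of at most $h^2$ points. There are therefore $\exp(O(h^3\log h))$ possibilities for the multiplication tables of $U$ and $V$, the embeddings of $K$ in them, and the conjugacy classes of the homomorphisms $U\to S_d$ and $V\to S_d$.

Fix these data and the homomorphism $U\to S_d$. The possible homomorphisms $V\to S_d$ are then conjugate under the centralizer of $K$. Since $K$ has at most $d/B+h^2$ orbits, this centralizer has order at most $d^{d/B+h^2}$. The lemma follows.
\end{proof}

Now let $n$ be large and let $\cS$ be a set of thin groups. By recursion on the order, call a group \emph{$\cS$-tame} if each of its nonabelian composition factors $T$ satisfies one of the following:
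\begin{enumerate}[(i)]
\item $\deg T\le n^{1-\eps}$;
\item $T\in\cS$;
\item $T$ has a proper $\cS$-tame subgroup $H$ with $[T:H]\le n$ and $|H|\ge|T|^\eps$.
\end{enumerate}
Tameness passes to normal subgroups, quotients and extensions, and it persists when $\cS$ is enlarged. By Lemma~\ref{lem:section}, a permutation group whose orbits all have size at most $\sqrt n$ is $\emptyset$-tame.

\begin{lemma}\label{lem:tame}
If $G\le S_d$ and $d\le n$, then $G$ is $\cS$-tame for some set $\cS$ of thin groups whose degrees exceed $n^{1-\eps}$ and have sum at most $2d$.
\end{lemma}

\begin{proof}
We use induction on $d+|G|$, the case $d=1$ being trivial. If $G$ is intransitive, it is an extension of a subgroup of $S_{d_1}$ by a subgroup of $S_{d_2}$, where $d_1+d_2=d$, and we take the union of the two sets. If $G$ is transitive and imprimitive, then either the size or the number of the blocks is at most $\sqrt n$. So either the kernel or the image of the action on blocks is $\emptyset$-tame, and we apply induction to the other.

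Let $G$ be primitive, with minimal normal subgroup $M\cong L^k$, where $L$ is a simple factor of $M$. Let $\cS$ be the set given by induction for $G_\alpha$. The quotient $G/M$ of $G_\alpha$ and the subnormal subgroup $L_\alpha$ of $G_\alpha$ are both $\cS$-tame. We are done if $L$ is $\cS$-tame, so suppose it is not.

Then $L$ is nonabelian and $\deg L>n^{1-\eps}$. Since $1<[L:L_\alpha]\le d$, the failure of (iii) gives $|L|^{1-\eps}<n$. Hence $\deg L>|L|^{1-2\eps}$, so $L$ is thin. Either case of Lemma~\ref{lem:socle} now gives $k\le2$.

Let $p$ be a prime dividing $d$, and let $P$ be a Sylow $p$-subgroup of $M$. Then $P$ has no fixed points, and $|P|<|L|^{4\eps}\le\sqrt n$. So $N_G(P)$ acts on the at most $d/2$ orbits of $P$ with $\emptyset$-tame kernel. By induction $N_G(P)$ is $\cS'$-tame for a set $\cS'$ with degree sum at most $d$. By the Frattini argument, so is $G/M$. As $\deg L\le d$, the set $\cS'\cup\{L\}$ is as required.
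\end{proof}

\begin{lemma}\label{lem:count}
Let $C$ be as in Theorem~\ref{thm:order}. There is $c=c(\eps)>0$ such that, for large $n$ and $|\cS|\le2n$, at most $\exp(n^{1-c})$ groups $G$ with $\log|G|\le C\log^3n$ are $\cS$-tame.
\end{lemma}

\begin{proof}
First we bound the number of groups of order $N$ with a given normal subgroup $K$ and a given quotient $Q$. There are at most $2^{\log^3N}$ homomorphisms $Q\to\Out K$. Each arises from at most $|H^2(Q,Z)|$ extensions, where $Z=Z(K)$. Restriction embeds $H^2(Q,Z)$ in $\prod_pH^2(Q_p,Z)$, where $Q_p$ is a Sylow $p$-subgroup of $Q$ (see \cite[Sections~IV.6 and III.10]{Br}). A power-commutator presentation of $Q_p$ has at most $\log^2|Q_p|$ relators, and an extension of $Z$ by $Q_p$ is determined by their values at lifts of the generators. So $|H^2(Q_p,Z)|\le|Z|^{\log^2|Q_p|}$. In total there are $\exp(O(\log^3N))$ groups.

Let $f(N)$ be the number of $\cS$-tame groups of order $N$, where $0<\log N\le C\log^3n$. The nonsimple ones are extensions of smaller tame groups. At most $1+n^{n^{1-\eps}\log N}+2n$ of the simple ones are cyclic or satisfy (i) or (ii). Those satisfying (iii) are counted by Proposition~\ref{prop:recover}. Put $2c=\min(\eps,\kappa)/2$ and $E=\exp(n^{1-2c})$. For large $n$ we obtain
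\[
f(N)\le E\max\bigl\{1,\ f(N_1),\ f(N_1)f(N/N_1)\bigr\},
\]
where $N_1$ ranges over the divisors of $N$ with $1<N_1<N$. By induction, $f(N)\le E^{2j-1}$ if $N$ is a product of $j$ primes. Since $j\le C\log^3n$, summing over $N$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A subgroup $G\le S_n$ has at most $[S_n:G]$ conjugates, so its conjugacy class contributes at most $|G|/n!$ to the probability.

Consider first the primitive groups $G\not\ge A_n$ with $\log|G|>C\log^3n$. By Theorem~\ref{thm:order}, each lies in a group $S_m\wr S_k$ with $n=\binom ml^k$ and $(k,l)\ne(1,1)$. These overgroups fall into at most $n^2$ conjugacy classes. They have order $\exp(O(\sqrt n\log n))$, since $m=O(\sqrt n)$ and $k\log m\le\log n$.

Now consider the primitive groups with $\log|G|\le C\log^3n$. Let $\sigma$ be the number of sets of thin groups whose degrees exceed $n^{1-\eps}$ and have sum at most $2n$. By Lemmas~\ref{lem:tame} and~\ref{lem:count}, there are at most $\sigma\exp(n^{1-c})$ possibilities for $G$ as an abstract group. Each has $\exp(O(\log^6n))$ subgroups, and hence at most that many transitive actions. Combining the two cases and decreasing $c=c(\eps)$, we find that for large $n$
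\[
p_n\le\sigma\exp(n^{1-c})/n!.
\]

Given $B$, choose $\eps$ as in Lemma~\ref{lem:thin}. Each set counted by $\sigma$ has at most $2n^\eps$ members, so
\[
\sigma\le(2n+1)^{2n^\eps}(2n)^{4n/B}=n!^{4/B+o(1)}.
\]
As $B$ is arbitrary, this proves (1). For (2), take $\eps=1/10$. By the odd order theorem and the Brauer--Fowler theorem there are no thin groups, so $\sigma=1$.
\end{proof}

\begin{remark}
The union bound over conjugacy classes is the one used in \cite{B89}, where CFSG supplies both the orders and the number of classes. Counting groups by way of their composition factors goes back to Neumann \cite{N}. For an early CFSG-free enumeration of groups, see Gallagher \cite{G}.
\end{remark}

\end{document}
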